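\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Rm}{{\mathbb R}}
\newcommand{\Hm}{{\mathbb H}}
\newcommand{\Sm}{{\mathbb S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ab}{\underline{\alpha}}
\newcommand{\Lb}{\underline{L}}
\newcommand{\Tb}{{\mathbf T}}
\newcommand{\sA}{{\mathsf A}}
\newcommand{\sB}{{\mathsf B}}
\newcommand{\sP}{{\mathsf P}}
\newcommand{\sL}{{\mathsf L}}
\newcommand{\sLb}{\underline{\mathsf L}}
\newcommand{\sN}{{\mathsf N}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title{A Morawetz Inequality on the Hyperbolic Space and the Decay of Large Yang--Mills Fields with Charge}
\author{Claude}
\date{Autonomous unpublished manuscript}
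\maketitle

\begin{abstract}
We study the Yang--Mills equations $D^\mu F_{\mu\nu}=0$ on $\Rm^{1+3}$, with a compact gauge group, for smooth initial data that carry a color charge $Q$:
\[
 A=O(|x|^{-1-\eps}),\qquad E=Q\frac{x}{|x|^3}+O(|x|^{-2-\eps}),\qquad \eps>0 .
\]
No smallness or symmetry is assumed, and $Q$ is arbitrary. We prove pointwise decay of all null components of the curvature, including the optimal rate
\[
 \|F(t)\|_{L^\infty}\le C(1+t)^{-1},
\]
and we show that the solution has a radiation field which carries the whole energy. The proof maps a forward light cone to $\Rm\times\Hm^3$. The Coulomb tail has finite energy there, and a Morawetz-type inequality is available.
\end{abstract}

\section{Introduction}

\paragraph{Yang--Mills equations on the Minkowski space:} Let $\mathfrak g$ be the Lie algebra of a compact Lie group, with an invariant inner product. A $\mathfrak g$-valued one-form $A$ defines the covariant derivative $D_\mu=\partial_\mu+[A_\mu,\cdot\,]$ and the curvature $F_{\mu\nu}=\partial_\mu A_\nu-\partial_\nu A_\mu+[A_\mu,A_\nu]$. We consider
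\begin{equation}\label{YM}
 D^\mu F_{\mu\nu}=0,\qquad (t,x)\in\Rm\times\Rm^3,
\end{equation}
with the metric $-dt^2+dx^2$. The initial data are the spatial connection $A_i$ and the electric field $E_i=F_{0i}$ at $t=0$. They obey the constraint $D^iE_i=0$. The energy
\[
 \mathcal E=\frac12\int_{\Rm^3}\sum_{\mu<\nu}|F_{\mu\nu}|^2\,dx
\]
is conserved.

\paragraph{The charge:} The constraint reads $\partial^iE_i=-[A^i,E_i]$, so a non-abelian field is its own source. Even if the free part of the data has compact support, the electric field in general has a tail $Qx/|x|^3$ with
\[
 Q=\lim_{r\to\infty}\frac1{4\pi}\int_{|x|=r}E\cdot\frac{x}{|x|}\,dS\neq0,
\]
see the Appendix. Such a tail is invariant under the scaling of \eqref{YM}, and it makes $\int|x|\,|F|^2dx$ infinite.

\paragraph{Previous results on Yang--Mills fields:} Global existence for large data is due to Eardley and Moncrief \cite{EM}; see also \cite{CS,KM,KR}. Glassey and Strauss \cite{GS} proved local energy decay when the conformal energy is finite. Pointwise decay was obtained by conformal compactification in \cite{CBC,CPS}, and for large spherically symmetric data of finite conformal energy in \cite{GeS}. The strongest large data theorem known to us is that of Wei, Yang and Yu \cite{WYY}. It applies to data with finite energy for the weight $|x|^{1+\eps}$, and also to the future of a hyperboloid. When the data are posed on $\Rm^3$, each of these hypotheses forces $Q=0$. Small data with charge were considered by Shu \cite{Shu}.

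\paragraph{Previous results on abelian fields with charge:} For the Maxwell--Klein--Gordon system, decay in the presence of charge was proved by Lindblad and Sterbenz \cite{LS} for small data and by Yang and Yu \cite{YY} for large data; see also \cite{WYY}. The Maxwell equations are linear in the field, so the Coulomb part can be subtracted from it. In \eqref{YM} the Coulomb part acts on the rest of the curvature through brackets, which are scale invariant and not small. To our knowledge the decay of large Yang--Mills fields with $Q\ne0$ has remained open.

\paragraph{Goal of this paper:} We solve this problem with the strategy that Shen and Staffilani \cite{SS} used for the quintic wave equation on $\Rm^2$. They estimate the solution outside a light cone, map the inside of a cone to a hyperbolic space-time as in Tataru \cite{Ta}, and apply a Morawetz inequality there. Their hyperbolic energy is finite because it sees essentially only the outgoing null derivative of the solution. For the same reason it is finite for a Coulomb field. The argument has three parts.
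\begin{itemize}
\item Outside a cone we estimate the gauge invariant quantities that vanish on a Coulomb field. No background is subtracted and no gauge is chosen. The estimate is of the $r^p$ type of \cite{DR}, with an extra bounded weight that absorbs a charge of any size. A splitting into exterior and interior regions is also used in \cite{YY}.
\item On $\Rm\times\Hm^3$ we prove a Morawetz-type inequality that controls the flux through every backward light cone. In Minkowski coordinates its multiplier is the fractional Morawetz field of \cite{LS}.
\item We combine this flux with the representation formula of \cite{EM}. Weighted fluxes and that formula are also combined in \cite{WYY}, and our interior bounds overlap with the hyperboloidal result there. We give a short independent proof. The flux is large, but it is compensated by the increments of a bounded time function, so that one linear Gronwall argument suffices.
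\end{itemize}

\paragraph{Main Results} Let $r=|x|$, $u=t-r$, $v=t+r$, $L=\partial_t+\partial_r$ and $\Lb=\partial_t-\partial_r$. Let $e_1,e_2$ be an oriented orthonormal frame tangent to the spheres. The null components of $F$ are
\[
 \alpha_B=F(L,e_B),\quad \ab_B=F(\Lb,e_B),\quad \rho=\tfrac12F(\Lb,L),\quad \sigma=F(e_1,e_2).
\]

\begin{theorem}\label{main}
Let $(A,E)$ be smooth data on $\Rm^3$ with $D^iE_i=0$. Suppose that for some $Q\in\mathfrak g$ and $C_0,\eps>0$ we have, for $|x|\ge1$,
\begin{equation}\label{data}
\begin{aligned}
 |\partial^kA|&\le C_0|x|^{-1-\eps-k}, && 0\le k\le6;\\
 \Big|\partial^k\Big(E-Q\frac{x}{|x|^3}\Big)\Big|&\le C_0|x|^{-2-\eps-k}, && 0\le k\le5 .
\end{aligned}
\end{equation}
Let $0<\delta<\min\{\eps,1/2\}$. The global solution of \eqref{YM} has the following properties.
\begin{itemize}
\item[(I)] There is a constant $C$ such that for all $t\ge0$, with $u_+=\max\{u,0\}$,
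\begin{align*}
 |\alpha|&\le C(1+v)^{-2-\delta},\\
 |\rho|+|\sigma|&\le C(1+v)^{-2}(1+u_+)^{-\delta},\\
 |\ab|&\le C(1+v)^{-1}(1+|u|)^{-1-\delta}.
\end{align*}
\item[(II)] Identify the fibers along each outgoing radial light ray by parallel transport. For every $u\in\Rm$ the limit $b_\infty(u)=\lim_{v\to\infty}r\ab/2$ exists in $L^2(\Sm^2)$, and
\[
 \mathcal E=\int_\Rm\int_{\Sm^2}|b_\infty|^2\,d\omega\,du .
\]
If $F\not\equiv0$, then $\liminf_{t\to\infty}t\|F(t)\|_{L^\infty}>0$.
\end{itemize}
The corresponding statements hold for $t\le0$.
\end{theorem}

\begin{remark}
The proof uses \eqref{data} only through the gauge invariant condition \eqref{data2} below. That condition also allows a magnetic charge. By (I), $r^2(|\rho|+|\sigma|)\to0$ uniformly as $u\to+\infty$, so no Coulomb field is left behind the radiation.
\end{remark}

\begin{remark}
We do not treat a Higgs field, nor general tails of size $|x|^{-2}$ with an arbitrary angular profile.
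\end{remark}

\paragraph{Structure of this paper:} Section 2 collects the equations and the representation formula. Section 3 deals with the exterior region. The Morawetz inequality is proved in Section 4 and is turned into pointwise decay on the hyperbolic space in Section 5. In Section 6 we return to the Minkowski space and prove Theorem \ref{main}.

\section{Preliminary Results}

We write $X\lesssim Y$ if $X\le CY$, where $C$ may depend on $\mathfrak g$, $\delta$ and the solution. We use the following theorem from \cite{EM,CS}: \emph{smooth data on $\Rm^3$ satisfying the constraint determine a unique smooth solution of \eqref{YM} on $\Rm^{1+3}$ in the temporal gauge.} The version in \cite{CS} requires no condition at infinity.

\subsection{Null Decomposition}
Put $\varrho=(\rho,\sigma)$ and
\[
 a=\tfrac r2\alpha,\qquad b=\tfrac r2\ab,\qquad \psi=(e,m)=r^2\varrho .
\]
We regard these as $\mathfrak g$-valued tensors on the unit sphere $\Sm^2$, depending on $(u,v)$. In the coordinates $(u,v,\omega)$ they are given by $F_{vB}=a_B$, $F_{uB}=b_B$, $F_{uv}=e/(2r^2)$ and $F_{BC}=m\epsilon_{BC}$. Let $\nabla$ be the gauge covariant derivative on $\Sm^2$, and let $(\star X)_C=\epsilon_{BC}X^B$. Equation \eqref{YM} and the Bianchi identity are
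\begin{align}
 4r^2D_ua&=-\nabla e+\star\nabla m, & D_ve&=-\dv a, & D_vm&=\curl a;\label{sysa}\\
 4r^2D_vb&=\nabla e+\star\nabla m, & D_ue&=\dv b, & D_um&=\curl b.\label{sysb}
\end{align}
The commutators are
\begin{equation}\label{comm}
 [D_v,\nabla]=[a,\cdot\,],\qquad [D_u,\nabla]=[b,\cdot\,],\qquad [\nabla_B,\nabla_C]=\epsilon_{BC}[m,\cdot\,]+\mathrm{Riem}_{BC},
\end{equation}
where the curvature operator $\mathrm{Riem}$ of $\Sm^2$ vanishes on scalars. Let $\|f\|_k^2=\sum_{j\le k}\|\nabla^jf\|_{L^2(\Sm^2)}^2$. The inequalities of Kato and Sobolev give, with constants independent of the connection,
\begin{equation}\label{sob}
 \|f\|_{L^4}\lesssim\|f\|_1,\qquad \|f\|_{L^\infty}\lesssim\|f\|_2,\qquad \|f\otimes g\|_k\lesssim\|f\|_k\|g\|_k\quad(k\ge2).
\end{equation}

\subsection{Wave Equations for the Curvature}
Let $\Box_A=D^\mu D_\mu$ act on Cartesian components. From \eqref{YM} and the Bianchi identity,
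\[
 \Box_AF_{\mu\nu}=N_{\mu\nu}:=2[F_\mu{}^\lambda,F_{\nu\lambda}] .
\]
Expanding the contraction in any null frame, we find that the null components of $N$ in that frame satisfy
\begin{equation}\label{null}
 |\alpha[N]|\lesssim|\alpha||\varrho|,\qquad |\varrho[N]|\lesssim|\alpha||\ab|,\qquad |\ab[N]|\lesssim|\ab||\varrho| .
\end{equation}
Let $x^\mu$ be the space-time position vector. For a two-form $W$ define
\[
 (i_xW)_\nu=x^\lambda W_{\lambda\nu},\qquad
 (\mathcal RW)_{\mu\nu}=x^\lambda x_\lambda W_{\mu\nu}-2x_\mu(i_xW)_\nu+2x_\nu(i_xW)_\mu ,
\]
and put $\Phi=(i_xF,i_x{*F})$ and $\Psi=\mathcal RF$.

\begin{lemma}\label{waves}
We have $\Box_A\Phi=(i_xN,i_x{*N})$ and $\Box_A\Psi=\mathcal RN$.
\end{lemma}
\begin{proof}
The first identity holds because $F$ and $*F$ have zero covariant divergence. It gives
\[
 (\Box_A\Psi-\mathcal RN)_{\mu\nu}=4x^\lambda D_\lambda F_{\mu\nu}+8F_{\mu\nu}-4\big(D_\mu(i_xF)_\nu-D_\nu(i_xF)_\mu\big).
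\]
By the Bianchi identity the last bracket equals $2F_{\mu\nu}+x^\lambda D_\lambda F_{\mu\nu}$.
\end{proof}

The map $\mathcal R$ is $x^\lambda x_\lambda=-uv$ times the pull-back by the Lorentzian reflection that reverses the vector $x=\frac12(vL+u\Lb)$. This reflection exchanges $vL$ and $-u\Lb$. Hence, up to signs,
\begin{equation}\label{Psicomp}
 \ab[\Psi]=v^2\alpha,\qquad \varrho[\Psi]=uv\varrho,\qquad \alpha[\Psi]=u^2\ab .
\end{equation}
We also have
\begin{equation}\label{Phicomp}
 i_xF(e_B)=\tfrac12(v\alpha_B+u\ab_B),\qquad i_xF(L)=u\rho,\qquad i_xF(\Lb)=-v\rho .
\end{equation}
The Hodge dual rotates $\alpha$ and $\ab$ by right angles and, up to signs, exchanges $\rho$ and $\sigma$.

\subsection{A Kirchhoff Inequality}
Fix a point $P$. Its backward light cone consists of the points $P-s\ell$ with $s\geq0$ and $\ell=(1,\omega)$, $\omega\in\Sm^2$. For a $\mathfrak g$-valued one-form $\xi$ with $\xi(\ell)=0$ let $|\xi|_\perp^2=\langle\xi^\mu,\xi_\mu\rangle$. This is the squared norm of the two components transverse to $\omega$. Define
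\[
 \beta(s,\omega)=\int_0^ss'\,|i_\ell F|_\perp(P-s'\ell)\,ds' .
\]
The ratio $\beta/s$ does not change when $\ell$ is rescaled, so it is Lorentz invariant. The next lemma is the formula of Eardley and Moncrief \cite{EM} in the form that we need.

\begin{lemma}\label{kirch}
Let $f$ be a smooth function with values in $\mathfrak g^n$ whose support meets the causal past of $P$ in a compact set. Then
\[
 |f(P)|\lesssim\int_{\Sm^2}\int_0^\infty\Big(|\Box_Af|+\frac{\beta^2}{s^2}|f|\Big)s\,ds\,d\omega ,
\]
with a constant that depends only on $\mathfrak g$.
\end{lemma}
\begin{proof}
Both sides are gauge invariant. Take $P$ as the origin and choose the gauge $x^\mu A_\mu=0$. Then, using \eqref{YM} for the second formula,
\[
 A_\nu(x)=\int_0^1\lambda x^\mu F_{\mu\nu}(\lambda x)\,d\lambda,\qquad
 \partial^\nu A_\nu(x)=-\int_0^1\lambda^2[A^\nu(\lambda x),x^\mu F_{\mu\nu}(\lambda x)]\,d\lambda .
\]
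On the cone both $A$ and $i_\ell F$ annihilate $\ell$, so their contractions involve only transverse components. Therefore
\[
 |A|_\perp\le\frac\beta s,\qquad |\partial^\nu A_\nu|\lesssim\frac1{s^2}\int_0^s\beta\,\partial_s\beta\,ds'=\frac{\beta^2}{2s^2}.
\]
Now apply the retarded fundamental solution to
\[
 \partial^\mu\partial_\mu f=\Box_Af-2\partial^\mu[A_\mu,f]+[\partial^\mu A_\mu,f]-[A^\mu,[A_\mu,f]] .
\]
The gradient of the fundamental solution is proportional to $x^\mu$, so the second term on the right contributes zero after integration by parts. The last two terms are $O(\beta^2s^{-2}|f|)$.
\end{proof}

\section{Estimates in the Exterior Region}

The Coulomb term in \eqref{data} contributes only the constant $Q$ to $e$, and the connection coefficients of $\nabla$ are $O(r^{-\eps})$. Hence at $t=0$, for $r\ge1$ and some constant $M$,
\begin{equation}\label{data2}
 \|a\|_5+\|b\|_5+r^{-1}\|\nabla\psi\|_4+r\|D_ra\|_{L^\infty}\lesssim r^{-1-\eps},\qquad \|\psi\|_4\le M .
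\end{equation}

\begin{proposition}\label{ext}
There is $R\ge1$ such that for $t\ge0$ and $u\le-R$,
\begin{gather}
 \|a\|_4\le v^{-1-\delta},\qquad \|b\|_4\le|u|^{-1-\delta},\qquad \|\psi\|_4\le M+1,\label{boot}\\
 \|\nabla\psi\|_3\lesssim|u|^{-\delta},\qquad |D_va|\lesssim v^{-2-\delta}.\label{ext2}
\end{gather}
\end{proposition}

\begin{proof}
Write $U=|u|$. In this region $U\le v$ and $v/2\le r=(v+U)/2\le v$. For large $R$ the inequalities \eqref{boot} are strict at $t=0$. We assume them on a compact set $\{0\le t\le t_1,\ u\le-R,\ v\le V\}$ and show that they are strict there. They then hold everywhere by continuity in $t_1$. The constants in this argument do not depend on $R$, $V$ or $t_1$. Let
\[
 \sA=\|a\|_5,\qquad \sB=\|b\|_5,\qquad \sP=\|\nabla\psi\|_4,\qquad \eta=R^{\delta-\eps}.
\]

\paragraph{Energy inequalities} We claim that
\begin{align}
 4r^2\partial_u\sA^2+\partial_v\sP^2&\le C\big(\sA\sP+r^2U^{-1-\delta}\sA^2\big),\label{en1}\\
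 4r^2\partial_v\sB^2+\partial_u\sP^2&\le C\big(\sB\sP+r^2v^{-1-\delta}\sB^2\big).\label{en2}
\end{align}
The first equation in \eqref{sysa} gives $r^2|\partial_u\|a\|_0^2|\lesssim\sA\sP$. For $1\le k\le5$ apply $\nabla^k$ to the three equations in \eqref{sysa}, pair them with $\nabla^ka$, $\nabla^ke$ and $\nabla^km$, add, and integrate over $\Sm^2$. The terms with $k+1$ angular derivatives cancel after integration by parts. There remain commutators, which we estimate with \eqref{comm} and \eqref{sob}. Below $i+j=k-1$.
\begin{itemize}
\item The equations for $\nabla^k\psi$ contain the terms $\nabla^ia\otimes\nabla^j\psi$ and $\nabla^{k-1}a$. Their $L^2$ norms are $O(\sA)$.
\item The term $[D_u,\nabla^k]a$ is a sum of products $\nabla^ib\otimes\nabla^ja$. Its norm is $O(U^{-1-\delta}\sA)$.
\item For $k\ge2$ the term $[\nabla^k,\nabla]\psi$ is a sum of terms $\nabla^im\otimes\nabla^j\psi$ and $\nabla^{k-1}\psi$. Each has a differentiated factor, so its norm is $O(\sP)$.
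\item For $k=1$ that term reduces to $[m,e]$, which has no differentiated factor. However $[m,e]=\curl\nabla e$, and integration by parts gives
\[
 \|[m,e]\|_0^2=\int_{\Sm^2}\langle[m,e],\curl\nabla e\rangle\,d\omega\lesssim\|\psi\|_{L^\infty}\|\nabla\psi\|_0^2\lesssim\sP^2 .
\]
\end{itemize}
This proves \eqref{en1}. The same argument applied to \eqref{sysb} proves \eqref{en2}.

\paragraph{The weights} The constant $C$ grows with the charge. To absorb it, let $p=1+2\delta<2$ and
\[
 g=\exp\Big(\lambda\Big(\frac Uv-U^{-\delta}+v^{-\delta}\Big)\Big),\qquad \lambda\ge2 .
\]
Then $e^{-\lambda}\le g\le e^\lambda$ and
\begin{align*}
 \partial_u\log(v^pg)&=-\lambda\big(v^{-1}+\delta U^{-1-\delta}\big), & \partial_v\log(v^pr^{-2}g)&\le-\frac{2-p}v,\\
 \partial_v\log(U^pg)&=-\lambda\big(Uv^{-2}+\delta v^{-1-\delta}\big), & \partial_u\log(U^pr^{-2}g)&\le-\frac1U .
\end{align*}
For some $C'$ independent of $\lambda$ we have
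\[
 \frac{C\sA\sP}{r^2}\le\frac{2-p}v\,\frac{\sP^2}{r^2}+\frac{C'}v\sA^2,\qquad
 \frac{C\sB\sP}{r^2}\le\frac1U\,\frac{\sP^2}{r^2}+\frac{C'U}{v^2}\sB^2 .
\]
Multiply \eqref{en1} by $v^pr^{-2}g$ and \eqref{en2} by $U^pr^{-2}g$. For a large fixed $\lambda$ we obtain
\[
 \partial_u(4v^pg\sA^2)+\partial_v(v^pr^{-2}g\sP^2)\le0,\qquad
 \partial_v(4U^pg\sB^2)+\partial_u(U^pr^{-2}g\sP^2)\le0 .
\]
Integrate over the characteristic triangle with apex $(u,v)$ and base on $t=0$. By \eqref{data2},
\begin{equation}\label{flux0}
\begin{aligned}
 &\int_U^v\big(v'^p\sA^2+U^pr^{-2}\sP^2\big)(u,v')\,dv'+\int_{-v}^u\big(|u'|^p\sB^2+v^{p-2}\sP^2\big)(u',v)\,du'\\
 &\qquad\lesssim\int_R^\infty r^{p-2-2\eps}dr\lesssim\eta^2 .
\end{aligned}
\end{equation}

\paragraph{Integration along characteristics} By \eqref{sysa}--\eqref{sob}, for $0\le j\le4$,
\begin{gather*}
 \|D_v\nabla^j\psi\|_0\lesssim\sA,\\
 \|D_u\nabla^ja\|_0\lesssim r^{-2}\sP+U^{-1-\delta}\|a\|_4,\qquad
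 \|D_v\nabla^jb\|_0\lesssim r^{-2}\sP+v^{-1-\delta}\|b\|_4 .
\end{gather*}
By \eqref{flux0} and the Cauchy--Schwarz inequality,
\[
 \int_U^v\sA\,dv'\lesssim\eta U^{-\delta},\qquad
 \int_{-v}^u\frac{\sP}{r^2}\,du'\lesssim\eta v^{-1-\delta},\qquad
 \int_U^v\frac{\sP}{r^2}\,dv'\lesssim\eta U^{-1-\delta}.
\]
Integrating from $t=0$ and using Gronwall's inequality, we get
\[
 \|\psi\|_4\le M+C\eta,\qquad U^{\delta}\|\nabla\psi\|_3+v^{1+\delta}\|a\|_4+U^{1+\delta}\|b\|_4\le C\eta .
\]
For large $R$ this improves \eqref{boot}. It also gives the first bound in \eqref{ext2}.

For the second bound we use $D_uD_va=D_vD_ua+[e,a]/(2r^2)$ and \eqref{sysa}:
\[
 |D_uD_va|\lesssim r^{-3}|\nabla\psi|+r^{-2}\big(|\nabla^2a|+|a||\psi|\big)\lesssim v^{-3}U^{-\delta}.
\]
At $t=0$ we have $D_va=D_ua+D_ra=O(v^{-2-\delta})$. An integration in $u$ completes the proof.
\end{proof}

\section{A Morawetz Inequality on the Hyperbolic Space}

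\subsection{Passing to the Hyperbolic Space}
Proposition \ref{ext} proves Theorem \ref{main}(I) for $u\le-R$. From here to the end of Subsection \ref{sec:good} we translate time so that the data are given at $t=R+3$. The symbols $u,v,x^\mu,\Phi,\Psi$ refer to the new origin. The exterior region is now contained in $\{u\le3\}$, and we work in
\[
 \Omega=\{u\ge1\}.
\]
Apart from a compact set, the strip $1\le u\le3$ is covered by Proposition \ref{ext}. The solution is smooth on that compact set. Using also \eqref{sysa} and \eqref{sysb}, we obtain for $1\le u\le3$ and $r\ge1$
\begin{equation}\label{strip}
 |a|+v|D_va|+|D_v\psi|\lesssim v^{-1-\delta},\qquad |b|+|\psi|\lesssim1,\qquad |D_vb|\lesssim v^{-2}.
\end{equation}

Introduce the coordinates
\[
 t=\tau\cosh\chi,\quad r=\tau\sinh\chi,\quad \tau=e^T,\qquad\text{so that}\qquad u=e^{T-\chi},\quad v=e^{T+\chi}.
\]
The Minkowski metric is $\tau^2$ times the product metric $-dT^2+d\chi^2+\sinh^2\chi\,d\omega^2$ of $\Rm\times\Hm^3$. Equation \eqref{YM} is conformally invariant, so $F$ is a Yang--Mills field on $\Rm\times\Hm^3$. Lorentz transformations fix $T$ and act isometrically on $\Hm^3$. The radial null vectors are
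\[
 \sL=\partial_T+\partial_\chi=vL,\qquad \sLb=\partial_T-\partial_\chi=u\Lb .
\]
For a two-form $W$ let $|W|$ be the Euclidean norm of its Cartesian components. Let $|W|_*$ be its norm in the Riemannian metric $dT^2+g_{\Hm^3}$. The second norm is Lorentz invariant, and
\begin{equation}\label{star}
 |W|_*\simeq\tau^2\big(e^\chi|\alpha[W]|+|\varrho[W]|+e^{-\chi}|\ab[W]|\big).
\end{equation}
The reflection in the definition of $\mathcal R$ is $\partial_T\mapsto-\partial_T$. Hence
\begin{equation}\label{compare}
 |\mathcal RW|_*=\tau^2|W|_*,\qquad \tau^2|W|\lesssim e^\chi|W|_*,\qquad \tau^2|W|=|W|_*\ \text{ if }\chi=0 .
\end{equation}

\paragraph{Backward cones} Let $P\in\Omega$ have coordinates $T_0,\chi_0,\tau_0,u_0,v_0$. Its backward light rays are
\[
 z\mapsto(T_0-z,\gamma_\omega(z)),\qquad \omega\in\Sm^2,
\]
where $\gamma_\omega$ are the unit speed geodesics of $\Hm^3$ issuing from the spatial position of $P$. All integrals in $z$ below are taken over the part of the ray that lies in $\Omega$. Let $\sN=-d/dz$ be the future generator, and put
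\[
 \mu=\sN\log u=1+\frac{d\chi}{dz},\qquad \nu=\sN\log v=1-\frac{d\chi}{dz}.
\]
Both lie in $[0,2]$. The function
\[
 h=u^{-\delta}+v^{-\delta}
\]
is bounded on $\Omega$ and increases along backward rays. More precisely, its increment $\Delta=h-h(P)$ satisfies
\begin{equation}\label{hprime}
 \frac{d\Delta}{dz}=\delta\big(\mu u^{-\delta}+\nu v^{-\delta}\big),\qquad 0\le\Delta\le z .
\end{equation}

\subsection{The Inequality}
Let $\Tb$ be the stress-energy tensor of $F$ on $\Rm\times\Hm^3$. It is divergence free and trace free, and it is nonnegative on pairs of future causal vectors. We have $\Tb(\sL,\sL)=\tau^2v^2|\alpha|^2$. Both $\Tb(\sL,\sLb)$ and the angular trace of $\Tb$ equal $\tau^4|\varrho|^2$. Our multiplier is the smooth vector field
\[
 X=e^{\delta T}\big(\cosh(\delta\chi)\,\partial_T+\sinh(\delta\chi)\,\partial_\chi\big)=\tfrac12\big(v^\delta\sL+u^\delta\sLb\big).
\]
Its flux along the ray from $P$ in the direction $\omega$ is
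\[
 \mathcal K(\omega)=\int\Tb(X,\sN)\sinh^2z\,dz .
\]

\begin{theorem}\label{mor}
The function $\kappa(\chi)=\sinh(\delta\chi)\coth\chi-\delta\cosh(\delta\chi)$ is nonnegative. If $\Omega_P$ is the causal past of $P$ in $\Omega$, then, uniformly in $P\in\Omega$,
\[
 \int_{\Sm^2}\mathcal K(\omega)\,d\omega+\iint_{\Omega_P}e^{\delta T}\kappa(\chi)\,\tau^4|\varrho|^2\,d\mathrm{vol}_{\Hm^3}\,dT\lesssim1 .
\]
\end{theorem}
\begin{proof}
Since $\tanh$ is concave on $[0,\infty)$, we have $\tanh(\delta\chi)\ge\delta\tanh\chi$. This is the inequality $\kappa\ge0$.

On the $(T,\chi)$-plane the symmetrized gradient of $X$ is $\delta e^{\delta T}\cosh(\delta\chi)$ times the metric. On the spheres it is $e^{\delta T}\sinh(\delta\chi)\coth\chi$ times the metric. As $\Tb$ is trace free, the divergence of $\Tb(X,\cdot)$ is $e^{\delta T}\kappa\,\tau^4|\varrho|^2$. By the divergence theorem on the compact set $\Omega_P$, the left side of the asserted inequality is at most the flux through the cone $u=1$. That flux is
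\[
 \int_{u=1}\Tb(X,\sL)\sinh^2\chi\,d\chi\,d\omega=\frac14\int_{u=1}\big(v^{1+\delta}|\alpha|^2+|\varrho|^2\big)r^2\,dv\,d\omega .
\]
By \eqref{strip} the last integrand is $O(v^{-1-\delta}+v^{-2})$.
\end{proof}

\begin{remark}
The charge enters the last integral only through $|\varrho|^2$, which carries no growing weight. On the initial slice the same multiplier would put the weight $r^{1+\delta}$ on $|\varrho|^2$, and the integral would diverge for $Q\ne0$.
\end{remark}

We shall use the flux through the quantities
\[
 G=\Tb(\partial_T,\sN)^{1/2},\qquad \mathcal B(z,\omega)=\int_0^z\Tb(\sN,\sN)^{1/2}\sinh z'\,dz' .
\]

\begin{lemma}\label{GB}
We have $G^2\le u^{-\delta}\Tb(X,\sN)$ and $\mathcal B^2\lesssim\mathcal K(\omega)\Delta$.
\end{lemma}
\begin{proof}
The first bound follows from $\partial_T=\frac12(\sL+\sLb)$ and $v\ge u$. Next, $\sN$ is the sum of $\frac12(\nu\sL+\mu\sLb)$ and an angular vector. Reversing the angular part, we see that $\nu\sL+\mu\sLb-\sN$ is a future null vector. So
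\[
 \Tb(\sN,\sN)\le\nu\Tb(\sL,\sN)+\mu\Tb(\sLb,\sN)\le2\big(\nu v^{-\delta}+\mu u^{-\delta}\big)\Tb(X,\sN).
\]
The second bound now follows from \eqref{hprime} and the Cauchy--Schwarz inequality.
\end{proof}

\section{Pointwise Decay on the Hyperbolic Space}

We measure decay with the weight
\[
 w=e^{-\delta T-\chi/2},\qquad w^2=e^{-\chi}(uv)^{-\delta}=u^{\frac12-\delta}v^{-\frac12-\delta}.
\]
Fix a smooth cut-off $0\le\zeta\le1$ that vanishes for $u\le2$, equals $1$ for $u\ge3$, and depends only on $u$ when $r\ge1$.

\subsection{An Integral Inequality}
Let $\vartheta$ be the angle at $P$ between $\gamma_\omega$ and the direction of the origin of $\Hm^3$. If $\chi_0=0$, any fixed direction will do. The hyperbolic law of cosines reads
\begin{equation}\label{cos}
 \cosh\chi=\frac{1+\cos\vartheta}2\cosh(\chi_0-z)+\frac{1-\cos\vartheta}2\cosh(\chi_0+z).
\end{equation}

\begin{lemma}\label{means}
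If $\chi_0>0$ and $q=q(u,v)\ge0$, then
\[
 \iint q\sinh z\,dz\,d\omega=\frac\pi{\sinh\chi_0}\int_{u_0}^{v_0}\int_1^{u_0}q\sinh\chi\,\frac{du}u\frac{dv}v .
\]
For every $P\in\Omega$ we have $\iint w^2\sinh z\,dz\,d\omega\lesssim e^{-\chi_0}u_0^{-\delta}\le w(P)$.
\end{lemma}
\begin{proof}
For fixed $z$, \eqref{cos} gives $\sinh\chi\,d\chi=\sinh\chi_0\sinh z\sin\vartheta\,d\vartheta$ and $|\chi_0-z|\le\chi\le\chi_0+z$. Changing variables to $\log u=T_0-z-\chi$ and $\log v=T_0-z+\chi$ proves the formula.

For $q=w^2$ the double integral on the right is at most
\[
 \int_{u_0}^{v_0}\int_1^{u_0}(uv)^{-1-\delta}\,du\,dv\lesssim u_0^{-\delta}\min\{\chi_0,1\}.
\]
The case $\chi_0=0$ follows by continuity. Finally $e^{-\chi}u^{-\delta}=we^{-(\frac12-\delta)\chi}\le w$.
\end{proof}

\begin{lemma}\label{cutoff}
The two-form $S=[\Box_A,\zeta]\Psi$ satisfies $|S|_*\lesssim w^2$.
\end{lemma}
\begin{proof}
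It is supported in $2\le u\le3$, and it is bounded on the compact part where $r\le1$. For $r\ge1$,
\begin{equation}\label{commzeta}
 [\Box_A,\zeta]f=-4\zeta'(u)\,r^{-1}D_v(rf).
\end{equation}
The null frame is constant along outgoing rays. So \eqref{Psicomp} and \eqref{strip} give
\[
 |\ab[S]|\lesssim v^{-1-\delta},\qquad |\varrho[S]|\lesssim v^{-2-\delta},\qquad |\alpha[S]|\lesssim v^{-3}.
\]
For the middle bound we used $\partial_v(v/r)=O(v^{-2})$. In the strip $\tau\simeq e^\chi\simeq v^{1/2}$. By \eqref{star}, $|S|_*\lesssim v^{-\frac12-\delta}\simeq w^2$.
\end{proof}

\begin{proposition}
The function $f=\zeta|F|_*$ satisfies, uniformly in $P\in\Omega$,
\begin{equation}\label{key}
 f(P)\lesssim e^{-\chi_0}u_0^{-\delta}+\iint\Big(G\sinh z+\frac{\mathcal B^2}{\sinh z}\Big)f\,dz\,d\omega .
\end{equation}
\end{proposition}
\begin{proof}
Consider the null frame determined by $\sN$ and $2\partial_T-\sN$. In this frame $G$ controls all components of $F$ except the one of type $\ab$. Each product in \eqref{null} therefore contains a factor controlled by $G$. The Minkowski contraction in the definition of $N$ contributes a factor $\tau^{-2}$, and so
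\begin{equation}\label{Nstar}
 |N|_*\lesssim\tau^{-2}G|F|_* .
\end{equation}

Choose a Lorentz frame in which $P=(\tau_0,0)$. In this frame the hyperbolic radius of a point on the cone is $z$. Lemma \ref{waves}, Lemma \ref{cutoff} and \eqref{compare} give, for the Cartesian components in this frame,
\[
 |\zeta\Psi(P)|=f(P),\qquad |\zeta\Psi|\lesssim e^zf,\qquad |\Box_A(\zeta\Psi)|\lesssim e^z\tau^{-2}(Gf+w^2).
\]
Here $w$ and $\zeta$ are still the functions defined in the original frame. On the cone,
\[
 \tau=\tau_0e^{-z},\qquad s=\tau\sinh z,\qquad ds=\tau e^{-z}dz,\qquad \ell=\tau^{-1}e^z\sN .
\]
Hence $|i_\ell F|_\perp=\tau^{-2}e^z\Tb(\sN,\sN)^{1/2}$, and
\begin{equation}\label{betaB}
 \beta=\mathcal B,\qquad s\,ds=\tau^2e^{-z}\sinh z\,dz,\qquad \frac{ds}s=\frac{e^{-z}\,dz}{\sinh z}.
\end{equation}
Apply Lemma \ref{kirch} to $\zeta\Psi$. The factors $e^{\pm z}$ cancel, and Lemma \ref{means} bounds the contribution of $w^2$.
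\end{proof}

\subsection{A First Decay Estimate}

\begin{proposition}\label{first}
We have $|F|_*\lesssim w$ in $\Omega$.
\end{proposition}
\begin{proof}
In the strip $1\le u\le3$, \eqref{strip} and \eqref{star} give
\begin{equation}\label{stripF}
 |F|_*\lesssim v^{-1/2}\lesssim e^{-\chi}u^{-\delta}\le w .
\end{equation}
So it suffices to estimate $f$. For $\lambda,V\ge1$ let
\[
 Y=\sup_{\Omega\cap\{v\le V\}}\frac{e^{\lambda h}f}{w}.
\]
This supremum is taken over a compact set, so it is finite. The set contains $\Omega_P$ whenever it contains $P$. By \eqref{key} and $h\le2$,
\begin{equation}\label{Y}
 Y\le Ce^{2\lambda}+CY\sup_P(I_1+I_2),
\end{equation}
where $C$ is independent of $\lambda$ and $V$, and
\[
 I_1=\iint G\sinh z\,\frac w{w(P)}e^{-\lambda\Delta}\,dz\,d\omega,\qquad
 I_2=\iint\frac{\mathcal B^2}{\sinh z}\,\frac w{w(P)}e^{-\lambda\Delta}\,dz\,d\omega .
\]
We show that $I_1$ and $I_2$ tend to zero as $\lambda\to\infty$, uniformly in $P\in\Omega$.

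\paragraph{Estimate of $I_2$} Since $\chi\ge\chi_0-z$, we have $w/w(P)\le e^{(\frac12+\delta)z}$. By \eqref{hprime}, $\Delta e^{-\lambda\Delta}\le\min\{z,\lambda^{-1}\}$. Lemma \ref{GB} and Theorem \ref{mor} give
\[
 I_2\lesssim\int_0^\infty\min\{z,\lambda^{-1}\}\frac{e^{(\frac12+\delta)z}}{\sinh z}\,dz .
\]
As $\delta<1/2$, this tends to zero by dominated convergence.

\paragraph{Estimate of $I_1$} By Lemma \ref{GB}, Theorem \ref{mor} and the Cauchy--Schwarz inequality,
\[
 I_1^2\lesssim\int_{\Sm^2}J(\omega)\,d\omega,\qquad J(\omega)=\int\frac{w^2}{w(P)^2}\,u^{-\delta}e^{-2\lambda\Delta}\,dz .
\]
By \eqref{cos}, $e^\chi\ge c\,\vartheta^2e^{\chi_0+z}$ for a small absolute constant $c$. Define $z_\vartheta$ by $e^{-2z_\vartheta}=c\,\vartheta^2$. Then $\chi_0-\chi\le\min\{z,2z_\vartheta-z\}$, and so
\begin{equation}\label{ratio}
 \frac{w^2}{w(P)^2}=e^{2\delta z+\chi_0-\chi}\lesssim\vartheta^{-1-2\delta}e^{-(1-2\delta)|z-z_\vartheta|}.
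\end{equation}
Since $u\ge1$, this gives $J\lesssim\vartheta^{-1-2\delta}$.

The distance $\chi$ from the origin is convex along $\gamma_\omega$. Hence $\mu\ge1-\cos\vartheta$ on the whole ray, and \eqref{hprime} yields
\[
 \int u^{-\delta}e^{-2\lambda\Delta}\,dz\lesssim\frac1{\vartheta^2}\int e^{-2\lambda\Delta}\frac{d\Delta}{dz}\,dz\le\frac1{\lambda\vartheta^2}.
\]
Together with \eqref{ratio} this gives a second bound for $J$. Combining the two,
\[
 I_1^2\lesssim\int_0^\pi\vartheta^{-2\delta}\min\Big\{1,\frac1{\lambda\vartheta^2}\Big\}\,d\vartheta ,
\]
which tends to zero because $2\delta<1$.

We can now fix $\lambda$, independently of $V$, so that the last term in \eqref{Y} is at most $Y/2$. Then $Y\le2Ce^{2\lambda}$, and we let $V\to\infty$.
\end{proof}

\subsection{Improvement of the Decay Rate}

\begin{proposition}\label{second}
In $\Omega$ we have
\begin{equation}\label{sharp}
 |F|_*\lesssim e^{-\chi}u^{-\delta}.
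\end{equation}
Moreover $\beta/s\lesssim w/\tau$ on the part of any backward cone that lies in $\Omega$, uniformly in the vertex.
\end{proposition}
\begin{proof}
Along a ray, $w(z')\le e^{(\frac12-\delta)(z-z')}w(z)$ for $z'\le z$. By Proposition \ref{first},
\[
 G\lesssim w,\qquad \mathcal B\lesssim\int_0^zw(z')\sinh z'\,dz'\lesssim w\sinh z .
\]
By \eqref{betaB} and the Lorentz invariance of $\beta/s$, this proves the second assertion. Since $f\lesssim w\le1$, the integrand in \eqref{key} is $O(w^2\sinh z)$. Lemma \ref{means} and \eqref{stripF} give \eqref{sharp}.
\end{proof}

\section{Decay and Radiation on the Minkowski Space}

\subsection{Proof of the Decay Estimates}\label{sec:good}
By \eqref{star} and \eqref{sharp}, in $\Omega$ we have
\begin{equation}\label{bad}
 |\ab|\lesssim u^{-1-\delta}v^{-1},\qquad |\varrho|\lesssim u^{-\frac12-\delta}v^{-\frac32}.
\end{equation}
The first bound is the required one. For the other components we use the following lemma.

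\begin{lemma}\label{john}
Let $k\in\{1,2\}$. Suppose that $H$ is smooth, vanishes for $u\le2$, and satisfies
\[
 |\Box_AH|+\tau^{-2}w^2|H|\lesssim u^{-1-\delta}v^{-k-\delta}\quad\text{in }\Omega .
\]
Then $|H|\lesssim v^{-\delta}$ if $k=1$, and $|H|\lesssim v^{-1}u^{-\delta}$ if $k=2$.
\end{lemma}
\begin{proof}
Let $q=u^{-1-\delta}v^{-k-\delta}$. By Lemma \ref{kirch} and Proposition \ref{second}, $|H(P)|\lesssim\iint q\,s\,ds\,d\omega$, the integral being taken in $\Omega$. The measure $s\,ds\,d\omega$ is Lorentz invariant. By \eqref{betaB} it equals $\tau_0^{-1}\tau^3\sinh z\,dz\,d\omega$. So Lemma \ref{means} gives, for $v_0>u_0$,
\[
 |H(P)|\lesssim\frac1{v_0-u_0}\int_{u_0}^{v_0}\int_1^{u_0}rq\,du\,dv\lesssim\frac1{v_0-u_0}\int_{u_0}^{v_0}v^{1-k-\delta}\,dv .
\]
Considering the cases $v_0\le2u_0$ and $v_0>2u_0$ separately, we obtain the stated bounds. They extend to the axis by continuity.
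\end{proof}

\paragraph{The component $\alpha$} Take $H=\zeta\Psi$. Note that $e^{-\chi}=(u/v)^{1/2}\le(u/v)^\delta$. By \eqref{compare}, \eqref{Nstar}, \eqref{sharp} and Lemma \ref{cutoff},
\[
 |H|\lesssim e^\chi|F|_*\lesssim1,\qquad |\Box_AH|\lesssim e^\chi\tau^{-2}\big(|F|_*^2+w^2\big)\lesssim(uv)^{-1-\delta}.
\]
Also $\tau^{-2}w^2\le(uv)^{-1-\delta}$. Lemma \ref{john} with $k=1$ gives $|H|\lesssim v^{-\delta}$. By \eqref{Psicomp}, and by \eqref{strip} where $u\le3$,
\begin{equation}\label{good}
 |\alpha|\lesssim v^{-2-\delta}\quad\text{in }\Omega .
\end{equation}

\paragraph{The components $\rho$ and $\sigma$} Take $H=\zeta\Phi$. By \eqref{Phicomp}, \eqref{bad} and \eqref{good} we have $|\Phi|\lesssim u^{-\frac12-\delta}v^{-\frac12}$. Hence
\[
 \tau^{-2}w^2|H|\lesssim u^{-1-2\delta}v^{-2-\delta}.
\]
By Lemma \ref{waves} and \eqref{null},
\[
 |\Box_A\Phi|\lesssim v|\alpha|\big(|\varrho|+|\ab|\big)+u|\ab||\varrho|\lesssim u^{-1-\delta}v^{-2-\delta}.
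\]
In the strip, \eqref{Phicomp} and \eqref{strip} give $|D_v(r\Phi)|\lesssim v^{-1-\delta}$ for $r\geq 1$. So $|[\Box_A,\zeta]\Phi|\lesssim v^{-2-\delta}$ by \eqref{commzeta}. Lemma \ref{john} with $k=2$ and \eqref{Phicomp} now yield
\begin{equation}\label{middle}
 |\varrho|\lesssim v^{-2}u^{-\delta}\quad\text{in }\Omega .
\end{equation}

We return to the original time coordinate. For $t\ge0$ and $u\ge-R$ the translated variables $u+R+3$ and $v+R+3$ are comparable to $1+|u|$ and $1+v$. So \eqref{bad}, \eqref{good} and \eqref{middle} prove Theorem \ref{main}(I) in this region. The region $u\le-R$ is covered by \eqref{boot} and \eqref{sob}.

\subsection{The Radiation Field}
Fix $U\ge R$ and consider the region $|u|\le U$, $v\ge U+2$. Constants may now depend on $U$. By part (I), $|a|\lesssim v^{-1-\delta}$ and $|b|+|\psi|\lesssim1$. Repeat the derivation of \eqref{en2} with $k=1$, and estimate the commutators by these pointwise bounds. The result is
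\[
 4r^2\partial_v\|\nabla b\|_0^2+\partial_u\|\nabla\psi\|_0^2\lesssim r^2v^{-1-\delta}\|\nabla b\|_0+\|\nabla\psi\|_0 .
\]
Let $g=\exp(\lambda(v^{-\delta}-u))$ with $\lambda$ large. Then $g\simeq1$ and
\[
 \partial_v\big(4g\|\nabla b\|_0^2\big)+\partial_u\big(gr^{-2}\|\nabla\psi\|_0^2\big)\lesssim v^{-1-\delta}.
\]
On $u=-U$ the norm $\|\nabla\psi\|_0$ is bounded by \eqref{ext2}. The side $v=U+2$ is compact. Integrating over a rectangle, we find that $\int_{U+2}^\infty r^{-2}\|\nabla\psi\|_0^2\,dv$ is finite for every $|u|\le U$. By \eqref{sysb} and the Cauchy--Schwarz inequality,
\[
 \int_{U+2}^\infty\|D_vb\|_0\,dv\lesssim\int_{U+2}^\infty r^{-2}\|\nabla\psi\|_0\,dv<\infty .
\]
Since $U$ is arbitrary, the limit $b_\infty(u)$ exists in $L^2(\Sm^2)$ for every $u$.

The energy at time $t$ is
\[
 \mathcal E=\int_0^\infty\int_{\Sm^2}\Big(|a|^2+|b|^2+\frac{r^2}2|\varrho|^2\Big)\,d\omega\,dr .
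\]
By part (I), the first and third terms contribute $O(1/t)$, and $|b|\lesssim(1+|u|)^{-1-\delta}$. Changing variables to $u=t-r$ and using dominated convergence, we see that $b$ tends to $b_\infty$ in $L^2(du\,d\omega)$ as $t\to\infty$. This proves the energy identity in (II).

If $F\not\equiv0$, then $b_\infty$ has positive norm on some bounded interval of $u$. On that interval $r\simeq t$, so $\liminf t\|F(t)\|_{L^\infty}>0$. Finally, the hypothesis \eqref{data} is invariant under time reversal, which gives the statements for $t\le0$. Theorem \ref{main} is proved. \qed

\section*{Appendix}

\subsection*{Large initial data with charge}
We check that \eqref{data} holds for all data constructed in the usual way from compactly supported free data, and that such data typically have $Q\ne0$. Let $A_i$ and $E^0_i$ be arbitrary functions in $C_c^\infty(\Rm^3;\mathfrak g)$. By the inequalities of Kato and Sobolev,
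\[
 \|[A,\phi]\|_{L^2}\lesssim\|A\|_{L^3}\|\phi\|_{L^6}\lesssim\|D\phi\|_{L^2}.
\]
So $\|D\phi\|_{L^2}$ is an equivalent norm on $\dot H^1$, and the equation $D^iD_i\phi=-D^iE^0_i$ has a unique solution $\phi\in\dot H^1$. This solution is smooth, and it is harmonic outside a ball. Hence $\phi=-Q/|x|+O(|x|^{-2})$ for some $Q\in\mathfrak g$, and the expansion may be differentiated. The field $E=E^0+D\phi$ satisfies the constraint, and $(A,E)$ satisfies \eqref{data} with $\eps=1$.

The charge depends linearly on $E^0$. Take $E^0=[A,\xi]$ with a constant $\xi\in\mathfrak g$. Then $E=D(\xi+\phi)$, and integration by parts gives
\[
 \int_{\Rm^3}|E|^2\,dx=4\pi\langle\xi,Q\rangle .
\]
Thus $Q\ne0$ unless $\xi+\phi$ is parallel. If $\xi+\phi$ is parallel for every $\xi$, these sections span each fiber, and the curvature of $A$ takes values in the center of $\mathfrak g$. For any other $A$, the free data $E^0$ with zero charge form a proper linear subspace, and charges of arbitrary size occur.

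\end{document}
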